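\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[subsubsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\vac}{\mathbf{1}}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title{growth of simple modules over vertex algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simple ordinary module over a positively graded, finitely strongly generated vertex superalgebra has an effective central charge, i.e., obeys Cardy's law. If the algebra is simple, then all of its finitely generated ordinary modules have the same effective central charge, and this number determines their characters up to a polynomial factor. The proof counts zeros and poles of determinants of correlation functions and makes no use of modular invariance.
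\end{abstract}

\maketitle

\section{introduction}

\subsection{ }
Let $M=\oplus_{h\geq 0}M_h$ be a graded vector space and $H_M(t)=\sum_h\dim M_h\,e^{-th}$ its character. One says that $M$ has {\em growth}, or {\em effective central charge}, $g(M)$ if
\begin{equation}
\label{def-growth}
\lim_{t\downarrow 0}\,t\log H_M(t)=\frac{\pi^2}{6}\,g(M).
\end{equation}
By a Tauberian theorem \cite{Ko}, this amounts to Cardy's law \cite{C},
\[
\log\dim M_{\leq h}=2\pi\sqrt{g(M)h/6}+o(\sqrt h).
\]

For irreducible representations of affine Lie algebras, Kac and Wakimoto \cite{KW1} proposed the more precise asymptotics
\begin{equation}
\label{kw-asympt}
H_M(t)\sim A\,t^{w/2}e^{\pi^2g/6t}
\end{equation}
and established it in the admissible case. The natural setting for these notions is that of a vertex algebra $V$, and there they have become a working tool, see e.g. \cite{DM,AvEM}. Two questions come before any other. Does the limit (\ref{def-growth}) exist for every simple $V$-module? If $V$ is simple, is it the same for all of them?

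The known answers rest on an explicit character formula, such as \cite{KT}, or on modular invariance. The latter is available if $V$ is $C_2$-cofinite \cite{Z,M} and, in the form of a differential equation, if $V$ is quasi-lisse \cite{AK}. Closest to the present paper is the recent work of Dong, Gao, Ren and Zhu \cite{DGRZ}. They define the growth of a simple $V$ as an upper limit, attach a simple M\"obius vertex algebra to each point of the associated variety, and bound the characters of these algebras in terms of that growth. Their bounds are two-sided when the conformal vector is algebraic in Zhu's algebra. A general vertex algebra, however, has continuous families of modules, its characters need not be modular, and no formula for them is known.

\subsection{ }
We answer both questions in the affirmative. Let $V$ be a vertex superalgebra that is strongly generated by finitely many vectors of positive real weight, and let $L$ be its simple graded quotient. Neither a conformal vector nor an invariant bilinear form is required. We prove that $V$ and {\em every simple ordinary $V$-module $M$ have growth}, and that
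\begin{equation}
\label{intro-ineq}
g(L)\leq g(M)\leq g(V).
\end{equation}
If $V$ is simple, then for every finitely generated ordinary module $M$ there is a constant $C$ such that
\begin{equation}
\label{intro-cardy}
t^{C}e^{\pi^2g(V)/6t}\leq H_M(t)\leq t^{-C}e^{\pi^2g(V)/6t},\qquad 0<t\leq 1/2.
\end{equation}
This covers all affine vertex superalgebras and $W$-superalgebras, universal or simple, at all levels, the critical one included.

The left half of (\ref{intro-ineq}) is an analogue of Bernstein's inequality \cite{B}: a module cannot be smaller than the simple vacuum module. For a simple self-contragredient vertex operator algebra this holds with no error term, namely $H_M(t)\geq H_V(t)$ for all $t>0$.

We do not prove (\ref{kw-asympt}). What is established is the existence of $g$ and, for modules over a simple algebra, the fact that the remaining factor is bounded above and below by powers of $t$.

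\subsection{ }
The paper is arranged as follows. In sect.~\ref{sect-bases} we choose monomial bases in a module and in its dual and represent each basis vector by a field whose weight is, on average, only slightly larger than the level of the vector. The spanning argument is a standard one \cite{KL,Li}, and the fields are built with a variant of Zhu's products \cite{Z}.

Sect.~\ref{sect-det} contains the main point. We form a determinant of $2n$-point functions and rescale half of the points. The poles of the resulting rational function are controlled by the weights of the fields, while its zeros at $0$ and $\infty$ are controlled by the character. Degrees of correlation functions are also the starting point of \cite{DGRZ}, but none of the results of that paper is used here.

In sect.~\ref{sect-growth} we deduce that $H_M(t/n)$ is roughly at least $H_M(t)^n$ if $M$ is simple. The opposite inequality holds for $V$ itself, by an argument in the spirit of the fusion product of Feigin and Loktev \cite{FL}. The main theorem is assembled in sect.~\ref{sect-main}, and sect.~\ref{sect-examples} gives examples.

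\section{monomial bases}
\label{sect-bases}

All vector spaces are complex superspaces, and $\tilde a$ is the parity of $a$. The words ``graded'' and ``homogeneous'' refer to the parity as well as to the $\RR$-grading at hand.

\subsection{Set-up}

\subsubsection{ }
Let $V$ be a vertex algebra with vacuum $\vac$, derivation $\partial$ and fields $a(z)=\sum_n a_{(n)}z^{-n-1}$. On any $V$-module one has the Borcherds identity
\begin{align}
\label{borcherds}
&\sum_{i\geq 0}\binom{k}{i}(a_{(n+i)}v)_{(k+l-i)}\\
&\qquad=\sum_{i\geq0}(-1)^i\binom{n}{i}\{a_{(k+n-i)}v_{(l+i)}-(-1)^{n+\tilde a\tilde v}v_{(n+l-i)}a_{(k+i)}\}.\nonumber
\end{align}

{\em Throughout the paper we assume that}

(1) $V=\oplus_{\Delta\in\RR_{\geq0}}V_\Delta$, $V_0=\CC\vac$, and $(V_\Delta)_{(n)}V_{\Delta'}\subset V_{\Delta+\Delta'-n-1}$;

(2) there is a finite set $\cS$ of homogeneous vectors of positive weight such that $V$ is spanned by the vectors $a^1_{(-n_1)}\cdots a^r_{(-n_r)}\vac$, $a^i\in\cS$, $n_i\geq1$.

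The weight of a homogeneous $a$ is denoted by $\Delta_a$. For an arbitrary $v\in V$ we let $|v|$ be the largest weight of a nonzero component of $v$.

\subsubsection{ }
An {\em ordinary module} is a $V$-module $M=\oplus_{h\in\RR_{\geq0}}M_h$ such that
\[
a_{(n)}M_h\subset M_{h+\Delta_a-n-1},\quad M_0\neq0,\quad \dim M_{\leq h}<\infty\text{ for all }h.
\]
If $w\in M_h$, we call $h=h(w)$ the {\em level} of $w$. The module is {\em simple} if it has no graded submodules other than $0$ and $M$. The number $\Delta_a-n-1$ is the {\em degree} of the mode $a_{(n)}$. A mode is {\em raising} if its degree is positive and {\em lowering} if it is negative. Modes act by composition on the right on $M^\vee=\oplus_hM_h^*$.

The sum $J$ of all proper graded submodules of $V$ does not meet $V_0$. The same is true of the submodule $J+\partial J$, and so $J$ is an ideal. Therefore $L=V/J$ is both a simple vertex algebra and a simple $V$-module.

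\subsubsection{ }
Unless stated otherwise, $0<t\leq1/2$. The letter $C$ stands for positive constants that depend only on $V$ and the module in question and may change from line to line. Note that a constant factor can always be absorbed in $t^{\pm C}$.

\subsection{Words}

\subsubsection{ }
\label{sect-words}
Let $M$ be a finitely generated ordinary module. Pick $h_0$ so that $E=M_{\leq h_0}$ generates $M$, taking $E=M_0$ if $M$ is simple, and fix a homogeneous basis of $E$. Order the set of raising modes of the elements of $\cS$. A {\em word} is an expression $b=y_1\cdots y_\ell\, e$, where $y_1\leq\cdots\leq y_\ell$ are such modes, called {\em letters}, and $e$ is a basis vector of $E$. Its {\em length} is $\ell(b)=\ell$. Words $e^*y_1\cdots y_\ell$ in $M^\vee$ are defined in the same way by means of lowering modes and a homogeneous basis of $M_0^*$.

\begin{lem}
\label{lem-basis}
(i) $M$ has a basis $\cB$ that consists of words and is closed under the deletion of letters.

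(ii) If $M$ is simple, then $M^\vee$ has a basis $\cB^\vee$ with the same properties.
\end{lem}

{\em Proof.} (i) Let $F_RM$ be spanned by the vectors $a^1_{(n_1)}\cdots a^r_{(n_r)}e$ with $a^i\in\cS$, $n_i\in\ZZ$, $e\in E$ and $\sum_i\Delta_{a^i}\leq R$. This filtration jumps on a discrete set of $R\geq0$.

A vector $v\in V_\Delta$ is a linear combination of vectors $a^1_{(-n_1)}\cdots a^r_{(-n_r)}\vac$ with $\sum_i\Delta_{a^i}\leq\Delta$. By (\ref{borcherds}) with $k=0$, a mode of such a vector acts on each $M_h$ as a finite sum of products of modes of $a^1,\ldots,a^r$, taken in various orders. Hence $v_{(n)}F_RM\subset F_{R+\Delta}M$, and the filtration is exhaustive. Next, (\ref{borcherds}) with $n=0$ gives
\[
[a_{(k)},a'_{(l)}]F_RM\subset F_{R+\Delta_a+\Delta_{a'}-1}M,\qquad a,a'\in\cS.
\]
Thus the modes of $a\in\cS$, regarded as operators of filtration degree $\Delta_a$, supercommute on $\gr M$. A mode that is not raising preserves $E=F_0M$ and therefore acts on $\gr M$ by zero. It follows that $\gr M$ is a quotient of $P\otimes E$, where $P$ is the free supercommutative algebra on the letters.

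Choose a monomial order on $P\otimes E$, and let $\cB$ consist of the words whose image in $\gr M$ is not a linear combination of the images of smaller words of the same level. Each level contains finitely many words, so $\cB$ is a basis of $\gr M$, hence of $M$. A multiple of a word outside $\cB$ is outside $\cB$, as required.

(ii) The annihilator in $M$ of the subspace generated by $M_0^*$ is a graded submodule that does not meet $M_0$, so it is zero. Thus $M_0^*$ generates $M^\vee$, and the proof of (i) applies with the order of factors reversed. \hfill$\qed$

\subsubsection{ }
Since $\cB$ is closed under deletion, a letter occurs in its words no more often, on average, than in a free bosonic Fock space. We shall use the following consequence.

\begin{lem}
\label{lem-moments}
The number of levels $h\leq x$ with $M_h\neq0$ is at most $C(1+x)^C$, and $H_M(t)\leq e^{C/t}$. Furthermore,
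\[
\sum_{b\in\cB}\ell(b)e^{-th(b)}\leq \frac{C\log(1/t)}{t}H_M(t),\qquad
\sum_{b\in\cB}h(b)e^{-th(b)}\leq \frac{C}{t^2}H_M(t).
\]
If $M$ is simple, the same holds for $\cB^\vee$.
\end{lem}

{\em Proof.} The raising modes of $a\in\cS$ have degrees $\delta_a+j$, $j\in\ZZ_{\geq0}$, where $0<\delta_a\leq1$. Every level is the sum of a level of $E$ and a nonnegative integral combination of $1$ and the $\delta_a$. This gives the first claim. The second follows from
\[
H_M(t)\leq\dim E\prod_{a,j}(1-e^{-t(\delta_a+j)})^{-1}.
\]

Let $y$ be a letter of degree $\delta$. Deleting $i$ copies of $y$ is an injection into $\cB$ from the set of words of $\cB$ that contain $y$ at least $i$ times. These words therefore contribute at most $e^{-ti\delta}H_M(t)$ to $H_M(t)$. Summing over $i\geq1$ and $y$, we find that the two sums in the lemma, divided by $H_M(t)$, are at most
\[
\sum_{a,j}\frac{1}{e^{t(\delta_a+j)}-1}\quad\text{ and }\quad h_0+\sum_{a,j}\frac{\delta_a+j}{e^{t(\delta_a+j)}-1}
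\]
respectively. Comparison with an integral bounds the latter by $C/t^2$. It also gives
\begin{equation}
\label{bose}
\sum_{j\geq0}\frac{1}{e^{\sigma+\tau j}-1}\leq\frac1\sigma+\frac1\tau\log\frac{1}{1-e^{-\sigma}},\qquad\sigma,\tau>0,
\end{equation}
which takes care of the former. The case of $\cB^\vee$ is identical. \hfill$\qed$

\subsection{Fields attached to words}

\subsubsection{ }
For $v\in V$ put $Y(v)=\sum_nv_{(n)}$. This is a well-defined collection of {\em blocks} $M_h\to M_{h'}$. In particular, $Y(v)w\in\prod_hM_h$ for $w\in M$, and $\phi Y(v)\in\prod_hM_h^*$ for $\phi\in M^\vee$. In either product, $w'+\cdots$ will mean a homogeneous vector $w'$ plus terms of strictly higher level.

For a homogeneous $a$, a vector $v$ of definite parity and integers $k,j\geq0$, define
\[
a\circ_{k,j}v=\sum_{i=0}^k\binom ki a_{(i-j-1)}v,\qquad\text{so that }|a\circ_{k,j}v|\leq|v|+\Delta_a+j.
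\]
Setting $n=-j-1$ in (\ref{borcherds}) and summing over $l$, we obtain, block by block,
\begin{equation}
\label{zhu-type}
Y(a\circ_{k,j}v)=\sum_{i\geq0}\binom{i+j}{j}\{a_{(k-j-1-i)}Y(v)+(-1)^{j+\tilde a\tilde v}Y(v)a_{(k+i)}\}.
\end{equation}

\begin{lem}
\label{lem-one-letter}
There is a constant $k$, depending only on $\cS$ and $h_0$, with the following properties.

(i) For each $v\in V$ of definite parity and each raising letter $y$ of degree $\delta$, there is a $v'$ of parity $\tilde y+\tilde v$ such that $|v'|\leq|v|+\delta+k$ and, for all $w\in E$,
\[
Y(v)w=w'+\cdots\ \Longrightarrow\ Y(v')w=yw'+\cdots.
\]

(ii) For each $u\in V$ of definite parity and each lowering letter $y$ of degree $-\delta$, there is a $u'$ of parity $\tilde y+\tilde u$ such that $|u'|\leq|u|+\delta+k$ and, for all $\phi\in M_0^*$,
\[
\phi Y(u)=\phi'+\cdots\ \Longrightarrow\ \phi Y(u')=\phi'y+\cdots.
\]
\end{lem}

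{\em Proof.} Take an integer $k\geq h_0+2\max_{a\in\cS}\Delta_a$, and write $y=a_{(n)}$.

(i) We have $j=k-1-n\geq0$, and we let $v'=a\circ_{k,j}v$. The modes $a_{(k+i)}$ kill $E$. Hence (\ref{zhu-type}) says that $Y(v')w$ is obtained from $Y(v)w$ by applying $a_{(n)}$ plus modes of larger degree. Also $\Delta_a+j=\delta+k$.

(ii) We have $n\geq0$, and we let $u'=(-1)^{n+\tilde a\tilde u}a\circ_{n,n}u$. The modes $a_{(-1-i)}$ are raising, so $\phi a_{(-1-i)}=0$. Hence $\phi Y(u')$ is obtained from $\phi Y(u)$ by applying $a_{(n)}$ plus modes of smaller degree. Also $\Delta_a+n=\delta+2\Delta_a-1$. \hfill$\qed$

\begin{cor}
\label{cor-upper}
If $M$ is a finitely generated ordinary module, then $H_M(t)\leq t^{-C}H_V(t)$.
\end{cor}

{\em Proof.} Let $b=y_1\cdots y_\ell\,e\in\cB$. Starting with $\vac$ and applying Lemma~\ref{lem-one-letter}(i) $\ell$ times, we get a vector $v_b$ with $Y(v_b)e=b+\cdots$ and $|v_b|\leq h(b)+k\ell(b)$. For a fixed $e$ these vectors are linearly independent, so at most $\dim V_{\leq x}$ of them have $|v_b|\leq x$. Therefore
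\[
\dim E\cdot H_V(t)\geq\sum_{b\in\cB}e^{-th(b)}e^{-tk\ell(b)}\geq t^CH_M(t).
\]
The last step is Jensen's inequality combined with Lemma~\ref{lem-moments}. \hfill$\qed$

\subsubsection{ }
\label{sect-simple-fields}
Now let $M$ be simple. After a change of parity we may assume that the even part $M_0^{\bar0}$ of $M_0$ is not zero. Fix even vectors $m\in M_0$ and $m'\in M_0^*$ with $m'(m)=1$.

\begin{lem}
\label{lem-fields}
There are a constant $C_0$ and vectors $v_b,u_c\in V$, for $b\in\cB$ and $c\in\cB^\vee$, of the same parity as $b$ and $c$ respectively, such that
\[
|v_b|\leq h(b)+C_0(1+\ell(b)),\qquad |u_c|\leq h(c)+C_0(1+\ell(c)),
\]
and, for all even $w\in M_0$ and $\phi\in M_0^*$,
\[
Y(v_b)w=m'(w)\,b+\cdots,\qquad \phi Y(u_c)=\phi(m)\,c+\cdots,
\]
where the dots stand for terms of level greater than $h(b)$ and $h(c)$ respectively.
\end{lem}

{\em Proof.} In view of Lemma~\ref{lem-one-letter}, it is enough to treat the finitely many words of length zero. Let $\cO\subset\text{End}\,M_0$ be the space of the blocks $M_0\to M_0$ of all $Y(v)$. A homogeneous $a$ contributes to it only if $\Delta_a\in\ZZ$, and (\ref{zhu-type}) with $k=\Delta_a$, $j=0$ shows that $\cO$ is an algebra.

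The submodule generated by a vector $w$ is spanned by the vectors $v_{(n)}w$, \cite{LL}, Proposition~4.5.6. Hence $\cO w=M_0$ for every nonzero homogeneous $w\in M_0$. So $M_0$ and $M_0^*$ are simple $\cO$-supermodules, and $M_0^{\bar0}$ is a simple $\cO^{\bar0}$-module. By Burnside's theorem there is a $\pi\in\cO^{\bar0}$ that acts on $M_0^{\bar0}$ as $w\mapsto m'(w)m$.

If $b\in M_0$, write $b=om$ with a homogeneous $o\in\cO$ and let $v_b$ have block $o\pi$. If $c\in M_0^*$, write $c=m'o$ and let $u_c$ have block $\pi o$. \hfill$\qed$

\section{determinants of correlation functions}
\label{sect-det}

\subsection{Zeros and poles}

\subsubsection{ }
Let $N$ be an ordinary module, $w\in N$, $\phi\in N^\vee$, and let $a^1,\ldots,a^r\in V$ be homogeneous. Recall that the series $\langle\phi,a^1(z_1)\cdots a^r(z_r)w\rangle$ is the expansion of a rational function with poles only on the hyperplanes $z_i=0$ and $z_i=z_j$. A permutation of the fields changes this function by the usual sign. Since $V$ has no negative weights, $a^i_{(k)}a^j=0$ for $k+1>\Delta_{a^i}+\Delta_{a^j}$. Hence {\em the pole at $z_i=z_j$ has order at most $\Delta_{a^i}+\Delta_{a^j}$.}

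\begin{defn}
An $n$-point system of size $D$ is a collection of homogeneous vectors $u_i^\alpha,v_i^\alpha\in V$, $1\leq i\leq n$, $1\leq\alpha\leq D$, all of the same parity. Its weight is
\[
W=\sum_{i,\alpha}(\Delta_{u_i^\alpha}+\Delta_{v_i^\alpha}).
\]
The system is nondegenerate on $N$ if, for some $m\in N_0$ and $m'\in N_0^*$, the $D\times D$ matrix of rational functions
\begin{equation}
\label{matrix}
A_{\alpha\beta}(x,z)=\langle m',u_1^\alpha(x_1)\cdots u_n^\alpha(x_n)\,v_1^\beta(z_1)\cdots v_n^\beta(z_n)\,m\rangle
\end{equation}
has nonzero determinant.
\end{defn}

\subsubsection{ }
Denote by $\Sigma_N(D)$ the sum of the $D$ smallest levels of $N$, counted with multiplicity.

\begin{thm}
\label{thm-count}
If an $n$-point system of size $D$ and weight $W$ is nondegenerate on $N$, then $\dim N\geq D$ and $2\Sigma_N(D)\leq nW$. Consequently, for all $\tau>0$,
\begin{equation}
\label{count-H}
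H_N(\tau)\geq D\exp\Big(-\frac{\tau nW}{2D}\Big).
\end{equation}
\end{thm}

{\em Proof.} Put $K=\CC(x_1,\ldots,x_n,z_1,\ldots,z_n)$ and consider the nonzero rational function
\[
f(s)=\det A(x,sz)\in K(s).
\]
Apart from $0$ and $\infty$, its only possible poles are the points $s=x_i/z_j$. Each term of the determinant uses each row and each column once, so the pole at $x_i/z_j$ has order at most $\sum_\alpha\Delta_{u_i^\alpha}+\sum_\beta\Delta_{v_j^\beta}$. These numbers add up to $nW$. A rational function has as many zeros as poles, whence
\begin{equation}
\label{orders}
\ord_0f+\ord_\infty f\leq nW.
\end{equation}

Let $\{e\}$ be a homogeneous basis of $N$ and $\{e^*\}$ the dual basis. Write $u^\alpha(x)$ and $v^\beta(z)$ for the two products of fields in (\ref{matrix}), and let $w_\beta=\sum_j\Delta_{v_j^\beta}$. The function $\langle e^*,v^\beta(z)m\rangle$ is homogeneous in $z$ of degree $h(e)-w_\beta$; it vanishes unless this number is an integer. Thus the expansion at $s=0$ is
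\[
A_{\alpha\beta}(x,sz)=\sum_e\langle m',u^\alpha(x)e\rangle\,\langle e^*,v^\beta(z)m\rangle\,s^{h(e)-w_\beta}.
\]
By the Cauchy--Binet formula, $f$ is a sum over $D$-element subsets $I$ of the basis, the term of $I$ being a multiple of $s$ to the power $\sum_{e\in I}h(e)-\sum_\beta w_\beta$. Hence $\dim N\geq D$ and
\[
\ord_0f\geq\Sigma_N(D)-\sum_\beta w_\beta.
\]
To expand at $s=\infty$ we interchange the two products of fields. The resulting sign does not depend on $\alpha,\beta$, and we get
\[
A_{\alpha\beta}(x,sz)=\pm\sum_e\langle m',v^\beta(z)e\rangle\,\langle e^*,u^\alpha(x)m\rangle\,s^{-h(e)-w_\beta}.
\]
As before, this gives
\[
\ord_\infty f\geq\Sigma_N(D)+\sum_\beta w_\beta.
\]
Adding the two bounds and using (\ref{orders}), we obtain $2\Sigma_N(D)\leq nW$. Finally, by convexity the $D$ smallest levels contribute at least $D\exp(-\tau\Sigma_N(D)/D)$ to $H_N(\tau)$. \hfill$\qed$

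\subsection{Nondegenerate systems}

\subsubsection{ }
Let $M$ be simple, and keep the notation of sect.~\ref{sect-simple-fields}. For a level $h$ and a parity $\epsilon$ such that $d(h,\epsilon)=\dim M_h^\epsilon$ is not zero, let $\cB_{h,\epsilon}\subset\cB$ and $\cB^\vee_{h,\epsilon}\subset\cB^\vee$ be the corresponding sets of words. Each has $d(h,\epsilon)$ elements. Let $\lambda(h,\epsilon)$ be the average length of a word in $\cB_{h,\epsilon}\sqcup\cB^\vee_{h,\epsilon}$, and put
\[
\kappa(h,\epsilon)=h+C_0(1+\lambda(h,\epsilon)).
\]

\begin{lem}
\label{lem-system}
For each $n\geq1$ there is an $n$-point system of size $D=d(h,\epsilon)^n$ and weight $W\leq 2nD\,\kappa(h,\epsilon)$ that is nondegenerate on $M$.
\end{lem}

{\em Proof.} Put $v[z]=z^{\Delta_v}v(z)$ for a homogeneous $v$, and extend by linearity. The block $M_g\to M_{g'}$ of $v[z]$ is $z^{g'-g}$ times that of $Y(v)$. For ${\bf c}\in(\cB^\vee_{h,\epsilon})^n$ and ${\bf b}\in(\cB_{h,\epsilon})^n$ consider
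\[
B_{{\bf c}{\bf b}}=\langle m',u_{c_1}[x_1]v_{b_1}[z_1]\,u_{c_2}[x_2]v_{b_2}[z_2]\cdots u_{c_n}[x_n]v_{b_n}[z_n]\,m\rangle.
\]
This is a formal series in $q_i=z_i/x_i$ and $r_i=x_{i+1}/z_i$, the exponents being the levels of the intermediate vectors. They lie in a discrete submonoid of $\RR_{\geq0}$. Such series form a ring, and setting all $r_i=0$ is a ring homomorphism.

This homomorphism sends $B_{{\bf c}{\bf b}}$ to $\langle m',T_1\cdots T_nm\rangle$, where $T_i$ is the block $M_0^{\bar0}\to M_0^{\bar0}$ of the even operator $u_{c_i}[x_i]v_{b_i}[z_i]$. By Lemma~\ref{lem-fields},
\[
T_iw=q_i^{h}\,\langle c_i,b_i\rangle\,m'(w)\,m+\text{higher powers of }q_i.
\]
So the image of $B_{{\bf c}{\bf b}}$ is divisible by $(q_1\cdots q_n)^h$, and the constant term of the quotient is $\prod_i\langle c_i,b_i\rangle$. These numbers form the $n$-th tensor power of an invertible matrix. Hence $\det B\neq0$.

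Each row of $B$ is a finite sum of rows obtained by replacing the vectors $u_{c_i}$ with some of their homogeneous components. The determinant is multilinear in the rows, so one can make such a replacement in every row and keep it nonzero. Do the same with the columns. After that, up to monomial factors in the rows and columns and one common sign, the entries are expansions of the rational functions (\ref{matrix}) of an $n$-point system. This system is nondegenerate, and by Lemma~\ref{lem-fields} its weight is at most
\[
\sum_{\bf c}\sum_i|u_{c_i}|+\sum_{\bf b}\sum_i|v_{b_i}|\leq2nD\,\kappa(h,\epsilon).
\]
\hfill$\qed$

\subsubsection{ }
What distinguishes the vacuum module is that it is seen inside every other module at short distances. For $u,v\in V$ let $\gamma(u,v)$ be the coefficient of $\vac$ in $Y(u)v$.

\begin{lem}
\label{lem-short-distance}
The following conditions on a $1$-point system $\{u^\alpha,v^\alpha\}$ are equivalent:

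(i) it is nondegenerate on $L$;

(ii) $\det(\gamma(u^\alpha,v^\beta))\neq0$;

(iii) it is nondegenerate on every ordinary module.
\end{lem}

{\em Proof.} Let $N$ be ordinary, $m\in N_0$, $m'\in N_0^*$ and $m'(m)=1$. For homogeneous $u,v$, the expansion of $\langle m',u(x)v(z)m\rangle$ at $x=z$ is
\[
\sum_k(x-z)^{-k-1}\langle m',(u_{(k)}v)(z)m\rangle,\qquad u_{(k)}v\in V_{\Delta_u+\Delta_v-k-1}.
\]
Since $V_0=\CC\vac$, the product of this function and $(x-z)^{\Delta_u+\Delta_v}$ tends to $\gamma(u,v)$ as $x-z\downarrow0$. So (ii) implies (iii). If $N=L$, then only the terms with $u_{(k)}v\in V_0$ survive, and the function equals $\gamma(u,v)(x-z)^{-\Delta_u-\Delta_v}$. So (i) implies (ii). That (iii) implies (i) is clear. \hfill$\qed$

\section{growth}
\label{sect-growth}

To shorten the formulas we work with $G(M)=\pi^2g(M)/6$.

\subsection{Simple modules}

\subsubsection{ }
First we show that one level accounts for the whole character, up to a power of $t$.

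\begin{lem}
\label{lem-good-level}
Let $M$ be a simple ordinary module. For each $t$ there is a pair $(h,\epsilon)$ such that
\[
d(h,\epsilon)\,e^{-t\kappa(h,\epsilon)}\geq t^CH_M(t).
\]
\end{lem}

{\em Proof.} Give the pair $(h,\epsilon)$ the probability $d(h,\epsilon)e^{-th}/H_M(t)$. By Lemma~\ref{lem-moments}, the expectations of $h$ and $\lambda(h,\epsilon)$ are at most $Ct^{-2}$ and $Ct^{-1}\log(1/t)$. By Markov's inequality, the pairs with
\[
h\leq3Ct^{-2}\quad\text{and}\quad\lambda(h,\epsilon)\leq3Ct^{-1}\log(1/t)
\]
have total probability at least $1/3$. Their number is bounded by a power of $1/t$, again by Lemma~\ref{lem-moments}. So one of them has probability at least a fixed power of $t$. For this pair, $e^{-t(\kappa(h,\epsilon)-h)}$ is also at least a fixed power of $t$. \hfill$\qed$

\subsubsection{ }

\begin{thm}
\label{thm-simple}
If $M$ is a simple ordinary module, then the finite limit $G(M)=\lim_{t\downarrow0}t\log H_M(t)$ exists, and
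\[
H_M(t)\leq t^{-C}e^{G(M)/t}.
\]
\end{thm}

{\em Proof.} Let $G=\liminf_{\tau\downarrow0}\tau\log H_M(\tau)$; it is finite by Lemma~\ref{lem-moments}. Fix $t$, and let $d$ and $\kappa$ be the numbers attached to the pair of Lemma~\ref{lem-good-level}. Lemma~\ref{lem-system} and (\ref{count-H}) give
\[
\tau\log H_M(\tau)\geq n\tau\log d-(n\tau)^2\kappa
\]
for all $n\geq1$ and $\tau>0$. Take $n=\lfloor t/\tau\rfloor$ and let $\tau\downarrow0$. Then $G\geq t\log d-t^2\kappa$, that is,
\[
e^{G/t}\geq d\,e^{-t\kappa}\geq t^CH_M(t).
\]
This is the asserted bound, and it implies $\limsup_{t\downarrow0}t\log H_M(t)\leq G$. \hfill$\qed$

\subsubsection{ }
Here is the analogue of Bernstein's inequality.

\begin{thm}
\label{thm-bernstein}
(i) There is a constant $C$, depending only on $V$, such that $H_N(t)\geq t^CH_L(t)$ for every ordinary module $N$.

(ii) Let $V$ be a purely even, $\ZZ$-graded, simple, self-contragredient vertex operator algebra. Then $H_N(t)\geq H_V(t)$ for every ordinary module $N$ and all $t>0$.
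\end{thm}

{\em Proof.} (i) Apply Lemmas~\ref{lem-good-level} and~\ref{lem-system} to $M=L$ and $n=1$. By Lemma~\ref{lem-short-distance}, the resulting system is nondegenerate on $N$. So (\ref{count-H}) gives $H_N(t)\geq d\,e^{-t\kappa}\geq t^CH_L(t)$.

(ii) Normalize the nondegenerate invariant form by $(\vac,\vac)=1$. Its invariance implies that, for a homogeneous $u$,
\[
(e^{L_{-1}}u,v)=(-1)^{\Delta_u}\gamma(e^{L_1}u,v).
\]
Let $v^1,v^2,\ldots$ be a homogeneous basis of $V$ with weights $g_1\leq g_2\leq\cdots$, and let $u^1,u^2,\ldots$ be the dual basis. For each $D\leq\dim V$, the matrix $((e^{L_{-1}}u^\alpha,v^\beta))_{\alpha,\beta\leq D}$ is unitriangular. By multilinearity, we can replace each $e^{L_1}u^\alpha$ with one of its homogeneous components so that condition (ii) of Lemma~\ref{lem-short-distance} holds. The system obtained has weight at most $2\Sigma_V(D)$, and Theorem~\ref{thm-count} yields $\Sigma_N(D)\leq\Sigma_V(D)$.

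Let $h_1\leq h_2\leq\cdots$ be the levels of $N$. Convexity gives
\[
\sum_{i\leq D}(e^{-th_i}-e^{-tg_i})\geq t\sum_{i\leq D}e^{-tg_i}(g_i-h_i).
\]
The partial sums of $g_i-h_i$ are nonnegative and $e^{-tg_i}$ is nonincreasing, so the right-hand side is nonnegative by Abel summation. \hfill$\qed$

\begin{rem}
Item (ii) says that the quantum dimension in the sense of \cite{DJX} is at least $1$ whenever it exists. No rationality assumption is involved.
\end{rem}

\subsection{The algebra itself}

\subsubsection{ }
Apply sect.~\ref{sect-words} to $M=V$ and $E=\CC\vac$. The modes $a_{(n)}$, $n\geq0$, kill $\vac$. Hence $A=\gr V$ is a quotient algebra of the free supercommutative algebra on the letters $a_j=a_{(-1-j)}$, $a\in\cS$, $j\geq0$. It is graded by the weight $\Delta$ and by the filtration degree $R$, and we put $p=\Delta-R$. The letter $a_j$ has $p=j$ and $R=\Delta_a$.

The operator $\partial$ preserves the filtration and induces a derivation of $A$ with $\partial a_j=(j+1)a_{j+1}$. For $\tau,s>0$ let
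\[
\Phi(\tau,s)=\sum_{p,R}\dim A_{p,R}\,e^{-\tau p-sR},\qquad\text{so that }\Phi(t,t)=H_V(t).
\]

\begin{lem}
\label{lem-fusion}
$\Phi(t/n,s)\leq\Phi(t,s)^n$ for all $n\geq1$.
\end{lem}

{\em Proof.} Let $\hat A$ be the completion of $A$ with respect to $p$. The map
\[
\psi:A^{\otimes n}\to\hat A,\qquad v_1\otimes\cdots\otimes v_n\mapsto (e^{\partial}v_1)(e^{2\partial}v_2)\cdots(e^{n\partial}v_n)
\]
is an algebra homomorphism that preserves $R$. Put $a(z)=e^{z\partial}a_0=\sum_ja_jz^j$. Then $\psi$ sends $\partial^la_0$, placed in the $i$-th factor, to the derivative $a^{(l)}(i)$.

Given $j$, choose $j+1$ nodes from $\{1,\ldots,n\}$, each repeated at most $\lfloor j/n\rfloor+1$ times. The divided difference of $z^l$ at these nodes is $0$ if $l<j$ and $1$ if $l=j$. Therefore the divided difference of $a(z)$ equals $a_j$ plus terms with larger $p$. On the other hand, it is a linear combination of the $a^{(l)}(i)$ with $l\leq j/n$.

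Multiplying such elements we obtain, for each word $b\in\cB$ of bidegree $(p,R)$, an element $b'\in A^{\otimes n}$ with the following properties: it has degree $R$, all of its components have $p$-degree at most $p/n$, and $\psi(b')$ is $b$ plus terms with larger $p$. The elements $b'$ are then linearly independent. It follows that
\[
\sum_{b\in\cB}e^{-tp(b)/n-sR(b)}\leq\Phi(t,s)^n.
\]
\hfill$\qed$

\subsubsection{ }

\begin{thm}
\label{thm-algebra}
Whether or not $V$ is simple, the finite limit $G(V)=\lim_{t\downarrow0}t\log H_V(t)$ exists, and
\[
H_V(t)\geq t^{C}e^{G(V)/t}.
\]
\end{thm}

{\em Proof.} The quantity $-\partial_s\log\Phi(\tau,s)$ is the mean of $R$ over $\cB$ with respect to the weights $e^{-\tau p-sR}$. Deleting letters as in the proof of Lemma~\ref{lem-moments} and using (\ref{bose}), we get
\[
-\partial_s\log\Phi(\tau,s)\leq\sum_{a\in\cS}\sum_{j\geq0}\frac{\Delta_a}{e^{s\Delta_a+\tau j}-1}\leq\frac{C}{\tau}\log\frac1s,\qquad 0<\tau\leq s\leq\frac12.
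\]
Take $\tau=t/n$, integrate over $\tau\leq s\leq t$, and apply Lemma~\ref{lem-fusion}. The result is
\[
\log H_V(t/n)\leq\log\Phi(t/n,t)+Cn\log(1/t)\leq n\log H_V(t)+Cn\log(1/t),
\]
with $C$ independent of $n$ and $t$.

Let $G=\limsup_{\tau\downarrow0}\tau\log H_V(\tau)$; it is finite by Lemma~\ref{lem-moments}. Since $H_V$ is monotone, this upper limit can be computed along the sequence $\tau=t/n$. Multiplying the last inequality by $t/n$, we obtain
\[
G\leq t\log H_V(t)+Ct\log(1/t).
\]
This is the asserted bound, and it implies $\liminf_{t\downarrow0}t\log H_V(t)\geq G$. \hfill$\qed$

\subsection{Main result}
\label{sect-main}

\subsubsection{ }

\begin{thm}
\label{main}
Let $V$ be an $\RR_{\geq0}$-graded, finitely strongly generated vertex superalgebra with $V_0=\CC\vac$, and let $L$ be its simple graded quotient.

(i) The algebra $V$ and every simple ordinary $V$-module $M$ have growth, and $g(L)\leq g(M)\leq g(V)$.

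(ii) If $V$ is simple, then every finitely generated ordinary $V$-module $M$ has growth $g(V)$, and
\[
\log H_M(t)=\frac{\pi^2g(V)}{6t}+O\Big(\log\frac1t\Big)\quad\text{as }t\downarrow0.
\]
\end{thm}

\subsubsection{Proof.}
The limits in (i) exist by Theorems~\ref{thm-simple} and~\ref{thm-algebra}. The inequalities follow from Theorem~\ref{thm-bernstein}(i) and Corollary~\ref{cor-upper}.

In (ii) we have $V=L$, and the same two results give
\[
t^CH_V(t)\leq H_M(t)\leq t^{-C}H_V(t).
\]
Since $V$ is now a simple module over itself, both Theorem~\ref{thm-simple} and Theorem~\ref{thm-algebra} apply to it. They give $t^Ce^{G(V)/t}\leq H_V(t)\leq t^{-C}e^{G(V)/t}$. \hfill$\qed$

\subsection{Examples}
\label{sect-examples}

\subsubsection{ }
Let $\fg$ be a simple Lie algebra or a basic classical Lie superalgebra, and let $k\in\CC$. Fix an element $x$ of a Cartan subalgebra such that $0<\alpha(x)<1$ for all positive roots $\alpha$. Grade the universal affine vertex algebra $V^k(\fg)$ by giving weight $1-\alpha(x)$ to a root vector of root $\alpha$ and weight $1$ to the Cartan subalgebra.

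Every irreducible highest weight module of level $k$ is then a simple ordinary module, and $M_0$ is its highest weight line. By Theorem~\ref{main}(i), the corresponding specialization of its character has growth, for any highest weight and any level.

The $W$-superalgebra $\cW^k(\fg,f)$ with its Dynkin grading is strongly generated by finitely many vectors of positive weight \cite{KW2}. So Theorem~\ref{main}(i) applies to it, and Theorem~\ref{main}(ii) to its simple quotient, for all $f$ and $k$.

\subsubsection{ }
Let $V$ be the universal Virasoro vertex algebra of central charge $c$, so that $g(V)=1$, and let $M$ be a simple Verma module. If $c$ is generic, then $V$ is simple and $H_M(t)/H_V(t)=(1-e^{-t})^{-1}$. Thus the error term in Theorem~\ref{main}(ii) cannot be improved.

If $c=1-6(p-q)^2/pq$ with coprime $p,q\geq2$, then $g(L)=1-6/pq$, while $g(M)=1$. So both bounds in Theorem~\ref{main}(i) are attained by simple modules, and (ii) fails without the simplicity of $V$.

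\subsubsection{ }
Finite generation cannot be dropped either. Let $b$ be the generator of the Heisenberg vertex algebra of rank one, and let $V^{(j)}$, $j\geq1$, be the subalgebra generated by $\partial^{j-1}b$. It is simple, with character $\prod_{n\geq j}(1-e^{-tn})^{-1}$ and growth $1$. The tensor product of all the $V^{(j)}$ is a simple vertex algebra with finite dimensional weight spaces for which $t\log H(t)\to\infty$.

\end{document}
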